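\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=2cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{question}[equation]{Question}

\newcommand{\mumu}{\boldsymbol{\mu}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}

\title{Super-rigid Fano hypersurfaces with small alpha invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Cheltsov, Sarikyan and Zhuang that a smooth
$G$-birationally super-rigid Fano variety can have arbitrarily small $\alpha_G$-invariant.
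The same approach gives, for every integer $q\geqslant 2$, a singular birationally super-rigid
Fano variety $X$ with $\alpha(X)=\frac{1}{q}$. For $q=2$ this recovers their non-equivariant theorem.
Some of these varieties are K-unstable.
\end{abstract}

\maketitle

\tableofcontents

We work over the field of complex numbers.

\section{Introduction}
\label{section:intro}

Fix a Fano variety $X$ with terminal singularities and a finite group $G\subset\mathrm{Aut}(X)$
with $\mathrm{rk}\,\mathrm{Cl}^G(X)=1$. One calls $X$ \emph{$G$-birationally super-rigid}
if every $G$-birational map from $X$ to a $G$-Mori fibre space is an isomorphism \cite[\S~3.1]{CS}.
Its $\alpha_G$-invariant is
$$
\alpha_G(X)=\inf\big\{\mathrm{lct}(X,D)\ \big|\ D\sim_{\Q}-K_X\ \text{is an effective $G$-invariant $\Q$-divisor}\big\}.
$$
When $G$ is trivial, it is dropped from the notation.

Both notions are related to K-stability. Following Odaka and Okada \cite{OO},
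Kim, Okada and Won \cite{KOW} conjectured that birationally rigid Fano varieties are K-stable.
Stibitz and Zhuang \cite{SZ} confirmed this for birationally super-rigid Fano varieties with
$\alpha(X)>\frac12$, which led to

\begin{question}[{\cite{SZ}, see also \cite[Question~81]{DGO}}]
\label{question:SZ}
Must a birationally super-rigid Fano variety $X$ satisfy $\alpha(X)\geqslant\frac12$?
\end{question}

Cheltsov, Sarikyan and Zhuang showed that there is no positive lower bound in the equivariant setting.

\begin{theorem}[{\cite[Theorem~1.8]{CSZ}}]
\label{theorem:main}
Given $\epsilon>0$, one can find a smooth Fano variety $X$ and a finite group $G\subset\mathrm{Aut}(X)$
with $\mathrm{rk}\,\mathrm{Pic}^G(X)=1$ for which $X$ is $G$-birationally super-rigid and $\alpha_G(X)<\epsilon$.
\end{theorem}

They also showed that the constant in Question~\ref{question:SZ} cannot be increased.

\begin{theorem}[{\cite[Theorem~1.4]{CSZ}}]
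\label{theorem:half}
Given $\epsilon>0$, one can find a singular terminal Fano variety $X$ with $\mathrm{rk}\,\mathrm{Cl}(X)=1$
that is birationally super-rigid and satisfies $\frac12\leqslant\alpha(X)\leqslant\frac12+\epsilon$.
\end{theorem}

In \cite{CSZ}, Theorem~\ref{theorem:main} is proved for complete intersections of many Fermat hypersurfaces.
The proof describes base loci of symmetric linear systems by means of graph colourings,
and combines this with tie breaking, Nadel vanishing, inversion of adjunction, hypertangent divisors
and a count of lattice points. Theorem~\ref{theorem:half} is proved there by excluding, case by case,
the non-canonical centers on a weighted hypersurface from \cite{KOW2}, whose $\alpha$-invariant is computed in \cite{ST}.
A further equivariant example comes from \cite[Theorem~E]{CMS}: the space $\PP^7$ is $G$-birationally super-rigid
for the image $G$ of the Weyl group of type $\mathrm{E}_8$, and the invariant quadric gives $\alpha_G(\PP^7)\leqslant\frac14$.

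In this paper, we prove both theorems with different examples, for which none of this machinery is needed.
Theorem~\ref{theorem:main} follows from the next result by taking $q>\frac{1}{\epsilon}$.

\begin{theorem}
\label{theorem:Fermat}
Let $q\geqslant 2$ be an integer, set $d=2q$ and $n=3q-1$, and let
$$
X=\big\{x_0^d+x_1^d+\cdots+x_n^d=0\big\}\subset\PP^n.
$$
Let $G=\mumu_d^n\rtimes\mathfrak{S}_n$ act by fixing $x_0$, permuting $x_1,\ldots,x_n$
and multiplying them by $d$-th roots of unity.
Then $X$ is a smooth $G$-birationally super-rigid Fano variety with $\mathrm{Pic}(X)\cong\mathbb{Z}$ and $\alpha_G(X)=\frac1q$.
\end{theorem}

Theorem~\ref{theorem:half} follows from the case $q=2$ of our second result.

\begin{theorem}
\label{theorem:double}
For each integer $q\geqslant 2$, there is a singular terminal Fano variety $X$ with $\mathrm{rk}\,\mathrm{Cl}(X)=1$
that is birationally super-rigid and has $\alpha(X)=\frac1q$.
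\end{theorem}

For $q\geqslant 3$, this answers Question~\ref{question:SZ} in the negative. The construction also gives

\begin{corollary}
\label{corollary:unstable}
There is a birationally super-rigid terminal Fano variety that is not K-semistable.
\end{corollary}

Thus, the conjecture above fails in the form stated in \cite[Conjecture~1.1]{CSZ}, which allows terminal singularities.
Our examples do not decide the conjecture or Question~\ref{question:SZ} for smooth varieties.

The two proofs share one idea. We arrange that $-K_X\sim qS$ for an invariant prime divisor $S$,
while all other invariant divisors are only mildly singular for their degree.
The divisor $S$ makes the $\alpha$-invariant small. It does not affect super-rigidity,
because a mobile linear system has members that do not contain $S$.

The use of Fermat equations and monomial groups, with an invariant divisor of small degree, comes from \cite{CSZ}.
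The passage from log canonical to canonical singularities by halving the boundary is also known, see \cite[Remark~3.6]{CSZ}.
Our estimate for the Fermat hypersurface rests on the classical fact that logarithmic derivatives
have simple poles, as in the Mason--Stothers theorem \cite{Mason}.
In Theorem~\ref{theorem:double} we use weighted analogues of Pukhlikov's double spaces \cite{Pukhlikov}.
Hypersurfaces with large weights and mild singularities were used for other purposes in \cite{BPT,ETW}.

The paper is arranged as follows. Section~\ref{section:preliminary} contains a criterion for super-rigidity
and a lemma on differentiation. Theorem~\ref{theorem:Fermat} is deduced from them in Section~\ref{section:Fermat}.
Section~\ref{section:double}, which is independent of Section~\ref{section:Fermat},
proves Theorem~\ref{theorem:double} and Corollary~\ref{corollary:unstable}.

\section{Preliminary results}
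\label{section:preliminary}

Let $X$ be a normal $\Q$-factorial projective variety.
A \emph{divisor over $X$} is a prime divisor $E$ on a resolution $\rho\colon Y\to X$.
Its log discrepancy is $A(E)=1+\ord_E(K_Y-\rho^*K_X)$.
A pair $(X,D)$ is log canonical if $\ord_E(D)\leqslant A(E)$ for every $E$.
For a linear system $\M$, we write $\ord_E(\M)$ for the least value of $\ord_E$ on its members.

The only result on birational rigidity that we need is the Noether--Fano criterion.

\begin{theorem}[{\cite{Corti}, \cite[Theorem~3.3.1]{CS}}]
\label{theorem:NF}
Let $X$ be a terminal Fano variety, and let $G\subset\mathrm{Aut}(X)$ be a finite group with $\mathrm{rk}\,\mathrm{Cl}^G(X)=1$.
Suppose that
$$
\lambda\ord_E(\M)\leqslant A(E)-1
$$
whenever $E$ is an exceptional divisor over $X$, $\M$ is a $G$-invariant mobile linear system, and $\lambda\M\sim_{\Q}-K_X$.
Then $X$ is $G$-birationally super-rigid.
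\end{theorem}

\begin{lemma}
\label{lemma:criterion}
Let $X$ be a $\Q$-factorial Fano variety with $\mathrm{rk}\,\mathrm{Cl}(X)=1$, and let $G\subset\mathrm{Aut}(X)$ be a finite group.
Let $S$ be a $G$-invariant prime divisor with $-K_X\sim qS$, where $q\geqslant 1$. Suppose that
\begin{enumerate}
\item $A(E)\geqslant 2$ for every exceptional divisor $E$ over $X$;
\item $(X,S)$ is log canonical;
\item $(X,2qD)$ is log canonical for every effective $G$-invariant $\Q$-divisor $D\sim_{\Q}S$
whose support does not contain $S$.
\end{enumerate}
Then $X$ is terminal and $G$-birationally super-rigid, and $\alpha_G(X)=\frac1q$.
\end{lemma}

\begin{proof}
By (1), $X$ is terminal. Let $E$, $\M$ and $\lambda$ be as in Theorem~\ref{theorem:NF}.
Choose $M\in\M$ that does not contain $S$. Then (3) applies to
$D=\frac{\lambda}{q|G|}\sum_{\gamma\in G}\gamma(M)$. Since every $\gamma(M)$ lies in $\M$, we get
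$$
\lambda\ord_E(\M)\leqslant q\ord_E(D)\leqslant\frac{A(E)}{2}\leqslant A(E)-1.
$$
Hence $X$ is $G$-birationally super-rigid.

Let $B\ne S$ be an effective $G$-invariant $\Q$-divisor with $B\sim_{\Q}S$.
Then $B=tS+(1-t)D$ with $0\leqslant t<1$ and $D$ as in (3), so $(X,B)$ is log canonical by (2), (3) and convexity.
As $\mathrm{lct}(X,S)=1$, this gives $\alpha_G(X)=\frac1q$.
\end{proof}

The next lemma bounds the order of a polynomial in terms of any one of its monomials of top degree.

\begin{lemma}
\label{lemma:derivative}
Let $k=\dim(X)$, let $u_1,\ldots,u_k\in\C(X)$ be algebraically independent, and let $E$ be a divisor over $X$. Set
$$
\omega=\frac{\dd u_1}{u_1}\wedge\cdots\wedge\frac{\dd u_k}{u_k},\qquad \delta=1+\ord_E(\omega),
$$
where $\omega$ is viewed as a rational form on the resolution containing $E$.
If $g\in\C[u_1,\ldots,u_k]$ has degree $m$, and $u_1^{b_1}\cdots u_k^{b_k}$ is a monomial of degree $m$ occurring in $g$, then
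$$
\ord_E(g)\leqslant\sum_{i=1}^k b_i\ord_E(u_i)+m\delta.
$$
\end{lemma}

\begin{proof}
Let $t$ be an equation of $E$ at its generic point. For a non-zero rational function $\varphi$,
the form $\frac{\dd\varphi}{\varphi}-\ord_E(\varphi)\frac{\dd t}{t}$ is regular there.
So any wedge product of forms $\frac{\dd\varphi}{\varphi}$ has at most a simple pole along $E$.

Write $\partial_i=\partial/\partial u_i$, and let $\varphi\in\C[u_1,\ldots,u_k]$ satisfy $\partial_i\varphi\ne0$.
Replacing the $i$-th factor of $\omega$ by $\frac{\dd\varphi}{\varphi}$ gives the form $\frac{u_i\partial_i\varphi}{\varphi}\,\omega$.
Its order along $E$ is at least $-1$, which means that
$$
\ord_E(\varphi)\leqslant\ord_E(\partial_i\varphi)+\ord_E(u_i)+\delta.
$$
Since $\partial_1^{b_1}\cdots\partial_k^{b_k}g$ is a non-zero constant, the lemma follows by applying this inequality $m$ times.
\end{proof}

\section{The proof of Theorem~\ref{theorem:Fermat}}
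\label{section:Fermat}

We keep the notation of Theorem~\ref{theorem:Fermat}, and set $H_i=X\cap\{x_i=0\}$.
The hypersurface $X$ is smooth of dimension $n-1\geqslant 4$,
so $\mathrm{Pic}(X)=\mathbb{Z}[H_0]$ by the Lefschetz theorem, and $-K_X\sim qH_0$ by adjunction.
The divisor $S=H_0$ is smooth, irreducible and $G$-invariant.
Thus, conditions (1) and (2) of Lemma~\ref{lemma:criterion} hold.
Since $d=2q$, condition (3) is the following statement.

\begin{proposition}
\label{proposition:Fermat}
Let $D\sim_{\Q}H_0$ be an effective $G$-invariant $\Q$-divisor whose support does not contain $H_0$.
Then $(X,dD)$ is log canonical.
\end{proposition}

\begin{proof}
For a sufficiently divisible $m$, the divisor $mdD$ is cut out by a $G$-invariant form of degree $md$.
Such a form is a polynomial in $x_0^d,\ldots,x_n^d$.
After eliminating $x_n^d$ by the equation of $X$, it becomes $F(x_0^d,\ldots,x_{n-1}^d)$,
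where $F$ is homogeneous of degree $m$ and symmetric in its last $n-1$ variables.
As $H_0\not\subset\mathrm{Supp}(D)$, the form $F$ is not divisible by its first variable. Put
$$
u_i=\frac{x_i^d}{x_0^d}\quad(1\leqslant i\leqslant n-1),\qquad g=F(1,u_1,\ldots,u_{n-1}).
$$
Then $g$ is a symmetric polynomial in $u_1,\ldots,u_{n-1}$ of degree exactly $m$, and
\begin{equation}
\label{equation:divisors}
\mathrm{div}(g)=md(D-H_0),\qquad \mathrm{div}(u_i)=d(H_i-H_0).
\end{equation}

Let $E$ be a divisor over $X$, and set $h_i=\ord_E(H_i)\geqslant 0$.
We must show that $d\ord_E(D)\leqslant A(E)$.
Since $H_1\cap\cdots\cap H_n=\varnothing$, we may replace $E$ by a $G$-translate
and assume that its center is not contained in $H_n$.
The projection $(x_0:\cdots:x_{n-1})\colon X\to\PP^{n-1}$ is \'etale outside $H_n$.
So the functions $u_i$ are algebraically independent, and the form $\omega$ of Lemma~\ref{lemma:derivative}
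has divisor $-(H_0+\cdots+H_{n-1})$ on $X\setminus H_n$.
Computing the canonical divisors with $\omega$, we find
\begin{equation}
\label{equation:discrepancy}
A(E)=\delta+h_0+h_1+\cdots+h_{n-1}.
\end{equation}

Choose a monomial $u_1^{b_1}\cdots u_{n-1}^{b_{n-1}}$ of degree $m$ occurring in $g$.
By Lemma~\ref{lemma:derivative} and \eqref{equation:divisors},
$$
md\big(\ord_E(D)-h_0\big)\leqslant d\sum_{i=1}^{n-1}b_i(h_i-h_0)+m\delta.
$$
The terms with $h_0$ cancel. Since $g$ is symmetric, the inequality holds for every permutation of $b_1,\ldots,b_{n-1}$,
and averaging replaces each $b_i$ by $\frac{m}{n-1}$. Dividing by $m$, we obtain
$$
d\ord_E(D)\leqslant\frac{d}{n-1}\big(h_1+\cdots+h_{n-1}\big)+\delta\leqslant A(E),
$$
where the last step uses \eqref{equation:discrepancy} and $d=2q\leqslant 3q-2=n-1$.
\end{proof}

Now Lemma~\ref{lemma:criterion} gives Theorem~\ref{theorem:Fermat}, and with it Theorem~\ref{theorem:main}.

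\section{The proof of Theorem~\ref{theorem:double}}
\label{section:double}

Here the group is trivial, and large weights take over its role.
Fix $q\geqslant 2$, and choose pairwise coprime integers $p_1,p_2,p_3\geqslant 2$ such that the numbers
$$
a_1=p_2p_3,\qquad a_2=p_1p_3,\qquad a_3=p_1p_2
$$
are all at least $4q$. Since $a_j$ is invertible modulo $p_j$, there is an integer $s_j$ with
$$
2p_j\leqslant s_j<3p_j,\qquad s_ja_j\equiv q-1\pmod{p_j}.
$$
Then $e=1-q+s_1a_1+s_2a_2+s_3a_3$ is a positive multiple of $p_1p_2p_3$. Set $n=s_1+s_2+s_3$.
Let $w_0=1$, and let $w_1,\ldots,w_n$ be the list in which each $a_j$ appears $s_j$ times. Our variety is
$$
X=\Big\{y^2=\sum_{i=0}^n x_i^{2e/w_i}\Big\}\subset\PP(w_0,\ldots,w_n,e),
$$
where $x_i$ has weight $w_i$ and $y$ has weight $e$. Let $S$ be the prime divisor $X\cap\{x_0=0\}$.

The hypersurface $X$ is quasi-smooth and well-formed, and has dimension $n\geqslant 3$.
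Such a hypersurface is $\Q$-factorial, has Picard rank one, and satisfies the adjunction formula \cite[\S~3]{Dolgachev}.
Hence $\mathrm{rk}\,\mathrm{Cl}(X)=1$ and
$$
-K_X\sim(w_0+\cdots+w_n+e-2e)S=qS.
$$
It remains to check that $X$ is singular and satisfies the three conditions of Lemma~\ref{lemma:criterion}.

The variety $X$ is covered by the open sets $\{x_i\ne0\}=U_i/\mumu_{w_i}$ for $0\leqslant i\leqslant n$,
where $U_i\subset\mathbb{A}^{n+1}$ is the smooth hypersurface obtained by setting $x_i=1$.

\begin{lemma}
\label{lemma:terminal}
The maps $U_i\to X$ are \'etale in codimension one, the variety $X$ is singular,
and $A(E)\geqslant2$ for every exceptional divisor $E$ over $X$.
\end{lemma}

\begin{proof}
Let $P\in U_i$, let $\Gamma\subset\mumu_{w_i}$ be its stabilizer, and let $\zeta\in\Gamma$ be non-trivial.
As $\gcd(a_1,a_2,a_3)=1$, we have $\zeta^{a_j}\ne1$ for some $j$, and then $w_i\ne a_j$.
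Moreover, $\zeta^{a_j}$ is a $p_j$-th root of unity, since $w_i$ divides $p_1p_2p_3$.
The equation of $U_i$ is invariant, so $\zeta$ acts trivially on the normal line to $U_i$ at $P$.
Therefore $\zeta^{a_j}$ is an eigenvalue of $\zeta$ on $T_P(U_i)$ of multiplicity at least $s_j$.
In particular, $\Gamma$ contains no reflections. This proves the first assertion.
It also proves the second, because $\mumu_{w_1}$ fixes the point of $U_1$ where $y=1$ and all other coordinates vanish.

Near the image of $P$, the variety $X$ is analytically isomorphic to $\C^n/\Gamma$, with $\Gamma$ acting diagonally.
This is the toric variety given by the positive orthant and the lattice of all $t\in\mathbb{R}^n$ such that
$$
\mathrm{diag}\big(\exp(2\pi\sqrt{-1}\,t_1),\ldots,\exp(2\pi\sqrt{-1}\,t_n)\big)\in\Gamma.
$$
An exceptional divisor of a toric resolution corresponds to a non-zero lattice point $t$ of the orthant
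that is not a standard basis vector, and its log discrepancy is $t_1+\cdots+t_n$ \cite[\S~4]{Reid}.
If $t\in\mathbb{Z}^n$, this sum is at least $2$.
Otherwise $t$ represents some $\zeta\ne1$, and the sum is at least $s_j/p_j\geqslant2$ by the previous paragraph.
Divisors that are exceptional over this resolution also have $A(E)\geqslant 2$,
since the resolution is smooth and its relative canonical divisor is effective.
\end{proof}

Log canonicity can be checked on a finite cover that is \'etale in codimension one \cite[Proposition~5.20]{KM},
so we can check it on the varieties $U_i$. The pull-back of $S$ to each $U_i$ is smooth or empty,
and hence $(X,S)$ is log canonical. Only condition (3) is left.

\begin{proposition}
\label{proposition:double}
Let $D\sim_{\Q}S$ be an effective $\Q$-divisor whose support does not contain $S$.
Then $(X,2qD)$ is log canonical.
\end{proposition}

\begin{proof}
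The affine cone over $X$ is normal, so some multiple $mD$ is cut out by a weighted homogeneous polynomial $f(x,y)$ of degree $m$.
By the equation of $X$, the product $f(x,y)f(x,-y)$ is a polynomial $g(x_0,\ldots,x_n)$ of weighted degree $2m$.
It is not divisible by $x_0$, because neither factor vanishes on $S$.
Since $w_1,\ldots,w_n\geqslant 4q$, the ordinary degree of $g$ in the variables $x_1,\ldots,x_n$ is at most $\frac{m}{2q}$.

Every point of $X$ is the image of a point $P\in U_i$ such that either $i=0$ or $x_0(P)=0$.
Let $\pi\colon U_i\to\mathbb{A}^n$ be the double cover that forgets $y$, and put $Q=\pi(P)$ and $g_i=g|_{x_i=1}$. Then
$$
\mult_Q(g_i)\leqslant\frac{m}{2q}.
$$
Indeed, if $i=0$, then $g_i$ is a non-zero polynomial of degree at most $\frac{m}{2q}$.
If $x_0(P)=0$, the same is true of its restriction to the hyperplane $x_0=0$, and restriction does not decrease multiplicity.

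If $\pi$ is \'etale at $P$, then $\mult_P(f)\leqslant\mult_P(\pi^*g_i)=\mult_Q(g_i)$.
Otherwise the involution $y\mapsto-y$ fixes $P$, and $\pi$ is given in local analytic coordinates
by $(t_1,\ldots,t_n)\mapsto(t_1^2,t_2,\ldots,t_n)$, so that
$$
2\mult_P(f)=\mult_P(\pi^*g_i)\leqslant2\mult_Q(g_i).
$$
In both cases, the pull-back of $2qD$ to $U_i$ has multiplicity at most $1$ at $P$.
An effective $\Q$-divisor of multiplicity at most $1$ at a smooth point is log canonical there
\cite[Lemma~8.10]{Kollar}, and the proposition follows.
\end{proof}

Now Lemma~\ref{lemma:criterion} gives Theorem~\ref{theorem:double}, and with it Theorem~\ref{theorem:half}.

\begin{proof}[Proof of Corollary~\ref{corollary:unstable}]
Take $q=390$ and $(p_1,p_2,p_3)=(39,40,41)$. Then
$$
(a_1,a_2,a_3)=(1640,1599,1560),\qquad (s_1,s_2,s_3)=(97,91,92).
$$
So $X$ is birationally super-rigid, has dimension $n=280$, and satisfies $\alpha(X)=\frac{1}{390}$.
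But a K-semistable Fano variety of dimension $n$ has $\alpha$-invariant at least $\frac{1}{n+1}$ by \cite[Theorem~3.5]{FO}.
\end{proof}

\end{document}
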